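\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Net}{\mathcal{G}}
\newcommand{\Tri}{\mathcal{T}}
\newcommand{\GS}{\mathsf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SLE}{\mathrm{SLE}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Green's function with Fuchsian monodromy \\ and universality of the multi-point functions \\ of loop-erased random walk}
\author{Claude}
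\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-40pt}
\begin{abstract}
We compute the probability that loop-erased random walk across a planar domain passes through $n$ specified edges. We show that this probability, divided by the product of the one-edge probabilities, has a conformally invariant scaling limit, and that the limit is the same for all planar networks on which random walk converges to Brownian motion. Nothing is assumed about the networks at the scale of the edges. The limit is the corresponding ratio of Green's functions of $\SLE$, which gives an exact formula for the $n$-point Green's function of $\SLE$. We also show that the local pictures of the spanning tree at the $n$ edges become independent. The method is to give the Laplacian the monodromy of a hyperbolic metric with a cusp at each edge. A Pfaffian of its Green's function is then a Laurent polynomial with nonnegative coefficients, and the probabilities we want are among the coefficients.
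\end{abstract}
\tableofcontents

\section{Introduction}

A critical lattice model in the plane is described by its correlation functions. For the loop-erased random walk (LERW), which is the ``trunk'' of the uniform spanning tree, the $n$-point correlation function is the probability that the path passes through $n$ given edges. Kenyon \cite{Ken11} asked whether probabilities of this kind can be computed. One expects them to have conformally covariant limits that do not depend on the lattice. This does not follow from the convergence of the path to $\SLE$ \cite{LSW}, which says nothing about individual edges.

The case $n=1$ on $\Z^2$ is well understood. The exponent $3/4$ was found in \cite{Ken00}. Lawler \cite{Law14} expressed the edge probability through the Green's function on a double cover branched next to the edge, and Bene\v{s}, Lawler and Viklund \cite{BLV} obtained its sharp asymptotics. Kenyon and Wilson \cite{KW17} computed this Green's function exactly, and with it the local statistics of the tree around one edge of the trunk. For $n\ge2$ the double cover no longer isolates the event, because it also counts configurations in which some of the edges lie on closed loops.

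We treat here every $n$, on any sequence of planar networks for which random walk converges to Brownian motion from every starting point. This hypothesis covers:
\begin{enumerate}
\item Doubly periodic planar networks, after a linear change of coordinates.
\item Isoradial graphs with bounded angles (see \cite{CS}).
\item Random graphs such as the supercritical percolation cluster (see \cite{CCK}).
\item Any of these, with arbitrary changes of the conductances near the $n$ edges.
\end{enumerate}
Let $\eta$ be the LERW between two boundary points of a domain $D$, and let the edges $e_1,\dots,e_n$ converge to distinct points $z_1,\dots,z_n$ of $D$. Our main result (Theorem~\ref{thm:main}) is that
\begin{equation}\label{eq:main}
\frac{\Pr(e_1,\dots,e_n\in\eta)}{\Pr(e_1\in\eta)\cdots\Pr(e_n\in\eta)}\ \longrightarrow\ \frac{\GS(z_1,\dots,z_n)}{\GS(z_1)\cdots\GS(z_n)},
\end{equation}
where $\GS$ denotes the Green's functions of chordal $\SLE$. Each probability on the left depends strongly on the microscopic geometry, but this dependence cancels in the ratio. On $\delta\Z^2$, the probability of visiting $n$ given vertices is therefore asymptotic to $(c_*\delta^{3/4})^n\,\GS(z_1,\dots,z_n)$. This is the analogue for LERW of the theorem of Chelkak, Hongler and Izyurov \cite{CHI} on Ising spin correlations.

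The proof gives the limit explicitly. As an application we obtain formula~\eqref{eq:SLEformula} for $\GS(z_1,\dots,z_n)$, in terms of Fredholm determinants and a Pfaffian of size $2n+2$. It is a convergent series with one term for each isotopy class of path through the points. (It contains the unknown normalizing constant of the one-point function, which we do not evaluate.) As another application we show that, given that the trunk passes through $e_1,\dots,e_n$, the pictures of the tree near these edges are asymptotically independent. So the one-edge local statistics, of the kind studied in \cite{KW17}, determine the joint ones.

For $n\ge2$ the earlier results on $\Z^2$ are estimates on these probabilities \cite{BM,LV} and the convergence of the occupation measure of the path, due to Lawler and Viklund \cite{LV}. We use them only to identify our limit. The multi-point Green's functions of SLE were shown to exist in \cite{LW,LR,RZ18}, without formulas; for $\kappa=8/3$ there are predictions from conformal field theory \cite{Ale}. Yadin and Yehudayoff \cite{YY} showed that an invariance principle suffices for convergence of the path (see \cite{Uch} for the chordal case), and we use planarity in the same way as they do. The idea of reading topological information from the Laplacian of an $\SL$ connection is due to Kenyon \cite{Ken11}, and is developed in \cite{KW15,KK}, where \cite{KW15} shows that multi-edge probabilities are computable in principle. For double dimers the same idea is used in \cite{Ken14,Dub}, and Basok and Chelkak \cite{BC} recover the individual probabilities in the scaling limit by a delicate analysis of entire functions. Here that step is short, because our connections make every term nonnegative.

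Section~\ref{sec:background} contains background on connections, the invariance principle and $\SLE$. In Section~\ref{sec:positive} we construct the connections, and in Section~\ref{sec:exact} we derive the exact formula on a finite network. In Section~\ref{sec:local} we study harmonic functions near the marked edges. The scaling limit is taken in Section~\ref{sec:limit} and identified in Section~\ref{sec:SLE}. Section~\ref{sec:further} deals with local statistics and with the dependence on the domain.

\section{Background}\label{sec:background}

\subsection{Laplacian and loop-erased random walk}

Consider a finite graph drawn without crossings in the closed unit disk $\bar D$, with a conductance $c(e)>0$ on each edge. Its vertex set $A$ lies in $D$, some edges run from a vertex to $\partial D$, and every vertex is connected to $\partial D$. For $B\subset A$ let $\Delta_B$ be the Laplacian
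\[\Delta f(x)=\sum_{y\sim x}c(xy)\,(f(x)-f(y)),\qquad x\in B,\]
on functions that vanish off $B$. The Green's function is $G=\Delta_A^{-1}$.

Fix two edges that end at distinct points $a,b\in\partial D$, with inner endpoints $a^\circ,b^\circ$ such that $G(a^\circ,b^\circ)>0$. The LERW $\eta$ is the loop erasure of the random walk from $a^\circ$ conditioned to leave $D$ by the edge at $b$. By Wilson's algorithm \cite{Wil} it is also the branch from $a^\circ$ in the weighted spanning tree wired on $\partial D$, conditioned on this branch ending at $b$. If $c(\gamma)$ is the product of the conductances along a simple path $\gamma$ from $a^\circ$ to $b^\circ$, then
\begin{equation}\label{eq:LERW}
\Pr(\eta=\gamma)=\frac{c(\gamma)\det\Delta_{A\setminus\gamma}}{G(a^\circ,b^\circ)\det\Delta_A}.
\end{equation}

\subsection{Connections}

A \emph{connection} assigns to each directed edge a matrix $\phi_{xy}=\phi_{yx}^{-1}\in\SL(\R)$, which transports vectors from $y$ to $x$. We write $\phi_\gamma$ for the product along a path $\gamma$, and $\br uv=\det(u,v)$ for $u,v\in\R^2$. The Laplacian $\Delta^\phi$ acts on $\R^2$-valued functions, called \emph{sections}, with $\phi_{xy}f(y)$ in place of $f(y)$. Its inverse on $A$ is $G^\phi$. The form $\sum_x\br{f(x)}{\Delta_B^\phi h(x)}$ is antisymmetric, and its Pfaffian $Z(B)$ satisfies $Z(B)^2=\det\Delta^\phi_B$. Kenyon \cite{Ken11} proved that
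\begin{equation}\label{eq:CRSF}
Z(B)=\sum_{F}\ \prod_{e\in F}c(e)\prod_{\text{cycles $\gamma$ of $F$}}(2-\tr\phi_\gamma).
\end{equation}
The sum is over the subgraphs spanning $B$ in which each component is either a tree rooted outside $B$ or a graph in $B$ with exactly one cycle. For a scalar connection with $\phi_{xy}=\pm1$, the same sum with cycle weights $2-2\phi_\gamma$ equals the determinant of the Laplacian \cite{For}.

We need a version of \eqref{eq:CRSF} with paths; compare the grove formulas of \cite{KW15}.

\begin{lemma}\label{lem:pf}
Suppose $Z(A)\ne0$. For distinct vertices $s_1,\dots,s_{2k}$ and vectors $u_1,\dots,u_{2k}$,
\[Z(A)\Pf\big[\br{u_i}{G^\phi(s_i,s_j)u_j}\big]=\sum_\Gamma\sgn(\Gamma)\,Z(A\setminus\Gamma)\prod_{\gamma\in\Gamma}c(\gamma)\br{u_i}{\phi_\gamma u_j}.\]
Here $\Gamma$ runs over systems of disjoint simple paths pairing the $s_i$, the path $\gamma$ goes from $s_i$ to $s_j$ with $i<j$, and $\sgn(\Gamma)$ is the sign of the pairing. Also $Z(A)G^\phi(x,y)=\sum_{\gamma:x\to y}c(\gamma)Z(A\setminus\gamma)\phi_\gamma$ for all $x,y$.
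\end{lemma}
\begin{proof}
Put two Grassmann variables at each vertex, written as a linear map $u\mapsto\psi_x(u)$, with Berezin integral $\int\psi_x(u)\psi_x(v)=\br uv$. With $\epsilon_1,\epsilon_2$ the standard basis and $\psi=0$ on $\partial D$, let
\[\mathcal S=\sum_{\text{edges }xy}c(xy)\big(\psi_x(\epsilon_1)-\psi_y(\phi_{yx}\epsilon_1)\big)\big(\psi_x(\epsilon_2)-\psi_y(\phi_{yx}\epsilon_2)\big).\]
This is the quadratic form of $\Delta^\phi$, so by Wick's formula the left side equals $\int\prod_i\psi_{s_i}(u_i)\,e^{\mathcal S}$. Expand the exponential. A nonzero term has two variables at each vertex. At $s_i$ one is already present, so the other comes from the cross term of exactly one edge $s_iy$. Integrating at $s_i$ replaces $\psi_{s_i}(u_i)$ by $c(s_iy)\psi_y(\phi_{ys_i}u_i)$. Repeating this traces out a simple path which ends at another $s_j$. The vertices off the paths contribute $Z(A\setminus\Gamma)$. The last statement is the case of two insertions.
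\end{proof}

\subsection{The invariance principle}\label{sec:IP}

Let $D$ be a Jordan domain with analytic boundary. Let $\Net_\delta$, $\delta\to0$, be connected locally finite networks drawn in the plane without crossings. They satisfy the \emph{invariance principle} if, for some smooth neighborhood $D'$ of $\bar D$,
\begin{enumerate}
\item[(a)] the largest diameter of a face meeting $D'$ tends to $0$;
\item[(b)] whenever vertices $x_\delta$ converge to $x\in D'$, the random walk from $x_\delta$ converges in law to Brownian motion from $x$, both stopped on leaving $D'$, as curves up to reparametrization.
\end{enumerate}
We obtain a finite network by cutting the edges where they meet $\partial D$. The hypothesis is preserved, after shrinking $D'$, by conformal maps and by homeomorphisms that converge uniformly to the identity. So we may take $D$ to be the unit disk, and we may move the drawing by $o(1)$.

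Below, $U$ is a Jordan domain with closure in $D'$, bounded by finitely many analytic arcs. When we call a function \emph{harmonic} on a relatively open subset of $\bar U$, we include the condition that it vanishes on the part of $\partial U$ in that subset. Estimates are asserted for all sufficiently small $\delta$. The following facts are standard (see \cite{YY}).

\begin{lemma}\label{lem:standard}
Positive harmonic functions satisfy Harnack's inequality on compact subsets of $U$, uniformly in $\delta$. Uniformly bounded harmonic functions have subsequences converging locally uniformly to harmonic functions. After all conductances of $\Net_\delta$ are multiplied by a suitable constant, the Green's function of every $U$ converges, uniformly away from the diagonal, to the continuum Green's function $g_U(x,y)\sim-\frac1{2\pi}\log|x-y|$.
\end{lemma}
\begin{proof}
If $h\ge0$ is harmonic in a disk, the maximum principle gives a path from any vertex $x$ to the edge of the disk on which $h\ge h(x)$. For $x,y$ in the middle of the disk, the walk from $y$ surrounds $x$, and so hits this path, with probability at least a constant $c>0$. Thus $h(y)\ge c\,h(x)$. Harnack's inequality gives equicontinuity in the limit. Equicontinuity at $\partial U$ and harmonicity of limits follow from (b).

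Take a domain slightly smaller than $D'$, and divide its Green's function by the value at a fixed pair of points. A subsequential limit is positive and harmonic off the diagonal, so by B\^ocher's theorem it is $C(y)$ times the continuum Green's function. By symmetry $C$ is constant. For a subdomain $U$, subtract the harmonic extension of the boundary values.
\end{proof}

We assume from now on that the conductances are normalized in this way, and write $g=g_D$.

\subsection{Green's functions of \texorpdfstring{$\SLE$}{SLE(2)}}

For chordal $\SLE$ $\gamma$ in $D$ from $a$ to $b$, Rezaei and Zhan \cite{RZ18} proved that the limit
\[\GS(z_1,\dots,z_n)=\lim_{\varepsilon\to0}\varepsilon^{-3n/4}\Pr\big(\dist(z_j,\gamma)\le\varepsilon\text{ for all }j\big)\]
exists for distinct $z_j\in D$, and is positive and continuous. It is conformally covariant with exponent $3/4$ at each point. For one point \cite{LR},
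\begin{equation}\label{eq:G1}
\GS(z_j)=\hat c\,r_j^{-3/4}s_j^3,
\end{equation}
where $\hat c$ is a constant, $r_j$ is the conformal radius of $D$ at $z_j$, and $s_j=\sin\pi\omega_j$, with $\omega_j$ the harmonic measure from $z_j$ of a boundary arc between $a$ and $b$.

\section{Positive connections on the punctured disk}\label{sec:positive}

The connections in this section are the holonomies of hyperbolic metrics with cusps, and their parameters are Penner's $\lambda$-lengths \cite{Pen}, although we do not use the geometry. Lemmas~\ref{lem:polygon} and~\ref{lem:positive} are known in that setting \cite{FG,MSW,Thu}. We prove them because we need to control the signs.

\subsection{Weights of arcs}

The \emph{marked points} are $a,b\in\partial D$ and the \emph{punctures} $z_1,\dots,z_n\in D$. An \emph{arc} is a smooth curve between marked points, possibly equal, which is otherwise simple and avoids $\partial D$ and the marked points. Arcs are considered up to isotopy. An arc is \emph{trivial} if it is a loop enclosing no puncture. A \emph{triangulation} is a maximal set of disjoint nontrivial arcs. It has $3n+1$ arcs, two of which run along $\partial D$.

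A \emph{decorated connection} is a flat $\SL(\R)$ connection on $\bar D\setminus\{z_1,\dots,z_n\}$, together with a vector $u_s(\theta)$ at the points next to each marked point $s$ in the direction $\theta\in\R$. We require $u_s(\theta)$ to be nonzero and parallel as $\theta$ varies, and
\[u_s(\theta+2\pi)=-u_s(\theta).\]
So the monodromy around a puncture is $-(1+N)$ with $N^2=0$. If $\alpha$ is an arc from $s$ to $t$ whose tangent angle varies continuously from $\theta_0$ to $\theta_1$, its \emph{weight} is
\[\lambda(\alpha)=\br{u_s(\theta_0)}{\phi_\alpha u_t(\theta_1+\pi)}.\]
This is unchanged by isotopy, by adding $2\pi$ to both angles, and by reversing $\alpha$. A trivial arc has weight $0$.

\begin{lemma}\label{lem:polygon}
Let a polygon with corners $1,\dots,m$ in counterclockwise order be immersed in the disk, preserving orientation, so that exactly the corners go to marked points. Trivialize the connection over the polygon. Then there are vectors $v_i$, equal up to sign to the decorations at the corners, such that the arc from corner $i$ to corner $j$ has weight $\lambda_{ij}=\br{v_i}{v_j}$ whenever $i<j$.
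\end{lemma}
\begin{proof}
Suppose first that the polygon is convex and inscribed in a circle, with corners at angles $\beta_1<\dots<\beta_m<\beta_1+2\pi$. Let $v_i$ be the decoration on the branch $\beta_i+\frac\pi2<\theta<\beta_i+\frac{3\pi}2$. For $i<j$ the chord from $i$ to $j$ has angle $\theta=\frac12(\beta_i+\beta_j+\pi)$. Then $\theta$ lies on the branch chosen at $i$, and $\theta+\pi$ on the branch chosen at $j$, as required. A general polygon is the image of such a convex one. Since the polygon is simply connected, the action of the immersion on directions lifts continuously to real angles, and the lift commutes with $\theta\mapsto\theta+\pi$. We take the images of the branches above.
\end{proof}

\subsection{Positivity}

Given a triangulation $\Tri$ and positive numbers $\lambda=(\lambda_\alpha)_{\alpha\in\Tri}$, there is a decorated connection with these weights, unique up to gauge. Indeed, in each triangle there are three vectors with the prescribed brackets, unique up to $\SL$, and they define the decorations in its corners by the rule of Lemma~\ref{lem:polygon}. On the two sides of an arc we then have two pairs $(u_s(\theta_0),u_t(\theta_1+\pi))$ with the same nonzero bracket. We glue by the unique element of $\SL$ that matches them. We call these connections \emph{positive}, and write $\one$ for the one with all $\lambda_\alpha=1$.

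\begin{lemma}\label{lem:positive}
If $\alpha$ is a nontrivial arc, and $\gamma$ is a simple closed curve avoiding the marked points and enclosing a puncture, then $\lambda(\alpha)$ and $-\tr\phi_\gamma$ are Laurent polynomials in $\lambda$ with nonnegative integer coefficients. These polynomials depend only on the way the curve crosses the triangles. We have $-\tr\phi_\gamma\ge2$. At the connection $\one$, the weight $\lambda(\alpha)$ exceeds the minimal number of crossings of $\alpha$ with $\Tri$.
\end{lemma}
\begin{proof}
Suppose $\alpha\notin\Tri$, and draw $\alpha$ with the fewest crossings. The triangles it traverses glue to an immersed polygon, in which $\alpha$ runs from corner $1$ to a corner $k$. The first diagonal crossed is $(2,m)$. After crossing $(i,j)$ the arc enters a triangle with a third corner $l$, where $i<l<j$, and Lemma~\ref{lem:polygon} gives
\begin{equation}\label{eq:step}
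v_l=(\lambda_{lj}v_i+\lambda_{il}v_j)/\lambda_{ij}.
\end{equation}
By induction $v_k=pv_2+qv_m$, where $p,q$ are Laurent polynomials with nonnegative integer coefficients. The sum of the coefficients grows by at least $1$ with each crossing. Since $\lambda(\alpha)=p\lambda_{12}+q\lambda_{1m}$, the claims about $\alpha$ follow.

For $\gamma$, glue the triangles traversed in one turn. The first side $(1,m)$ and the last side $(i,i+1)$ are copies of the same arc. The monodromy identifies $(v_1,v_m)$ with $\pm(v_i,v_{i+1})$, the two signs being equal because the two brackets are. By \eqref{eq:step} the monodromy is, up to sign and inversion, a matrix whose entries are Laurent polynomials with nonnegative integer coefficients. Such a matrix in $\SL$ has trace at least $2$. To find the sign, take an arc $\alpha$ from $a$ to a puncture which crosses $\gamma$ once, and let $\alpha_\pm$ be its images under the two Dehn twists about $\gamma$. A twist inserts $\phi_\gamma^{\pm1}$ and changes the tangent angle by $2\pi$. As $\phi_\gamma+\phi_\gamma^{-1}=\tr\phi_\gamma$, we get
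\[\lambda(\alpha_+)+\lambda(\alpha_-)=-\tr\phi_\gamma\cdot\lambda(\alpha),\]
so the trace is negative.
\end{proof}

In particular the set of positive connections does not depend on $\Tri$.

\subsection{Diagrams and tours}

A \emph{diagram} is an isotopy class of disjoint simple curves, consisting of one path from $a$ to $b$ and some closed curves, which together pass through all the punctures. The marked points cut it into arcs and uncut closed curves. Its weight is
\[w_X=\prod_{\text{arcs }\alpha}\lambda(\alpha)\prod_{\text{uncut curves }\gamma}(2-\tr\phi_\gamma).\]
By Lemma~\ref{lem:positive} this is a Laurent polynomial with nonnegative integer coefficients in every triangulation. A \emph{tour} is a diagram with no closed curves. The complement of a tour is two disks, so by the Alexander trick the braid group on $n$ strands acts simply transitively on tours. We also recall that this group has no torsion \cite{FM}.

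Only finitely many arcs cross $\Tri$ a bounded number of times. So Lemma~\ref{lem:positive} shows that
\begin{equation}\label{eq:finite}
\text{for each $L$, only finitely many tours $T$ have $w_T(\one)\le L$.}
\end{equation}

The next lemma is a form of the ``proper Laurent monomial property'' of cluster algebras \cite{CILF}.

\begin{lemma}\label{lem:extract}
Let $T$ be a tour and $\Tri$ a triangulation containing its arcs, so that $w_T$ is a monomial. This monomial does not occur in $w_X$ for any diagram $X\ne T$.
\end{lemma}
\begin{proof}
If it occurs, then $w_X\ge w_T$ at every positive connection. For any braid $\sigma$, the expansion of $w_{\sigma X}$ in $\sigma\Tri$ is the same as that of $w_X$ in $\Tri$. Hence $w_{\sigma X}\ge w_{\sigma T}$ at every positive connection.

If $X$ is a tour, take $\sigma\ne1$ with $\sigma X=T$. Then $w_X\ge w_T\ge w_{\sigma T}\ge w_{\sigma^2T}\ge\cdots$.

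If $X$ is not a tour, consider an innermost closed curve of $X$. It encloses no puncture, and $w_X\ne0$, so it passes through at least two punctures. Let $\sigma$ be the Dehn twist about a curve just outside it. Then $\sigma\ne1$ and $\sigma X=X$, so again $w_X\ge w_{\sigma^kT}$ for all $k\ge0$.

In both cases the tours $\sigma^kT$ are distinct, which contradicts \eqref{eq:finite}.
\end{proof}

\section{The trunk through \texorpdfstring{$n$}{n} edges}\label{sec:exact}

\subsection{From paths to diagrams}

Take a finite network in the disk and edges $e_j=x_jy_j$, $1\le j\le n$, such that $a^\circ$, $b^\circ$ and the $x_j,y_j$ are distinct. Put a puncture $z_j$ beside $e_j$. Join it to $x_j$ and $y_j$ by two short curves, which with $e_j$ bound a thin triangle containing no other part of the graph. Label the endpoints so that $e_j$ goes clockwise about $z_j$ from $x_j$ to $y_j$. If $\eta$ contains every $e_j$, then replacing each $e_j$ by the two short curves and adding the two boundary edges gives a tour, the \emph{type} of $\eta$.

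A decorated connection restricts to a connection on the graph. Transport the decorations along the short curves and the boundary edges to get a vector $u_s$ at each vertex $s$ of the list $a^\circ,x_1,y_1,\dots,x_n,y_n,b^\circ$. We choose the angles $\theta^x_j,\theta^y_j$ at $z_j$ with $-2\pi<\theta^y_j-\theta^x_j<0$, so that $u_{x_j}$ and $u_{y_j}$ are parallel along $e_j$. Let $M$ be the antisymmetric matrix $M_{st}=\br{u_s}{G^\phi(s,t)u_t}$ indexed by this list. For a positive connection $Z(A)>0$ by \eqref{eq:CRSF}, and we define
\begin{equation}\label{eq:PhiG}
\Phi_\Net(\lambda)=c(e_1)\cdots c(e_n)\,\frac{Z(A)\,|\Pf M|}{G(a^\circ,b^\circ)\det\Delta_A}.
\end{equation}

\begin{theorem}\label{thm:exact}
There are numbers $p_X\ge0$, independent of $\lambda$, such that $\Phi_\Net=\sum_Xp_Xw_X$. For a tour $T$, the number $p_T$ is the probability that $\eta$ contains $e_1,\dots,e_n$ and has type $T$. It equals the coefficient of the monomial $w_T$ in $\Phi_\Net$, expanded in any triangulation containing $T$.
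\end{theorem}
\begin{proof}
Expand $Z(A)\Pf M$ by Lemma~\ref{lem:pf} and \eqref{eq:CRSF}. In each term the paths of $\Gamma$, joined up by the short curves, form a diagram $X$ together with the cycles of the forest. The term is $\pm w_X$ times a product of conductances. We claim that the sign is the same for all terms.

Orient the components of $X$ that meet marked points. Moving a pair $(x_j,y_j)$ within the list is an even permutation. So we may list $a^\circ$, then the pairs on the path in the order visited, then $b^\circ$, then the pairs on each closed component in order. If $z_j$ is entered through $y_j$, exchange $x_j$ with $y_j$ and replace $\theta_j^x$ by $\theta^x_j-2\pi$; the two changes of sign cancel. Now at every puncture the incoming vertex is listed first and $-2\pi<\theta^{\rm out}-\theta^{\rm in}<0$. We may add the same multiple of $2\pi$ to both angles, and so arrange that $\theta^{\rm in}-\pi$ is the tangent angle on arrival. Then $\theta^{\rm out}$ is this tangent angle plus the turn at $z_j$, taken in $(-\pi,\pi)$. Thus the brackets are exactly the weights of the arcs, except perhaps for the last arc of each component.

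For the path, the sign of the last bracket is determined by the total turning, which is the same for all simple paths between the two given boundary edges. A closed component has total turning $\pm2\pi$, which gives a factor $-1$. Its first listed vertex is paired with its last, and moving that vertex to the end gives another factor $-1$. This proves the claim, and with it the first statement.

The systems $\Gamma$ that give a tour $T$ are the paths of type $T$ with the edges $e_j$ removed. No cycle disjoint from such a path encloses a puncture, so $Z(A\setminus\Gamma)=\det\Delta_{A\setminus\Gamma}$. The second statement now follows from \eqref{eq:LERW}, and the third from Lemma~\ref{lem:extract}.
\end{proof}

\subsection{Examples}

For $J\subset\{1,\dots,n\}$ let $\Delta^J$ be the scalar Laplacian with monodromy $-1$ around the $z_j$ with $j\in J$. We write $\Delta^j$ for $\Delta^{\{j\}}$ and $G^j$ for its inverse, which is the antisymmetric Green's function on the double cover branched at $z_j$.

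The computation of signs above did not use positivity. Apply it to the single edge $e_j$, with monodromy $-1$ and with decorations $\pm\epsilon_1$ at $a,b$ and $\pm\epsilon_2$ at $z_j$. The only diagram of nonzero weight is the tour, and we recover Lawler's identity \cite{Law14}:
\begin{equation}\label{eq:onepoint}
\Pr(e_j\in\eta)=c(e_j)\frac{\det\Delta^j_A}{\det\Delta_A}\cdot\frac{|G^j(a^\circ,x_j)G^j(b^\circ,y_j)-G^j(a^\circ,y_j)G^j(b^\circ,x_j)|}{G(a^\circ,b^\circ)}.
\end{equation}

For two edges the sum over tours collapses. A tour cuts the disk into two quadrilaterals. Triangulate them, give weight $1$ to the five inner arcs, and let the weights of the two boundary arcs tend to $0$; these never occur in a denominator of \eqref{eq:step}. The identity $\lambda_{13}\lambda_{24}=\lambda_{12}\lambda_{34}+\lambda_{14}\lambda_{23}$ shows that all four diagonals have weight $1$. A half twist gives a new tour, made of the middle arc and two of these diagonals, and the first and last arcs of the old tour are diagonals on its two sides. By induction every tour has weight $1$. Every other diagram of nonzero weight contains a boundary arc. So the two-edge probability is a single $6\times6$ Pfaffian:
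\[\Pr(e_1,e_2\in\eta)=\Phi_\Net(1,1,1,1,1,0,0).\]

\section{Harmonic functions near the marked points}\label{sec:local}

From now on the networks satisfy the invariance principle. The two boundary edges converge to distinct points $a,b\in\partial D$, the edges $e_j$ converge to distinct points $z_j\in D$, and $\Pr(e_j\in\eta)>0$ for each $j$. After moving the drawing by $o(1)$, the boundary edges end exactly at $a,b$ and the punctures are exactly at the $z_j$. We usually omit $\delta$ from the notation for vertices and edges.

The entries of $M$ involve harmonic functions at microscopic distance from the marked points, where we know nothing about the network. We show that the unknown geometry enters only through a fixed linear change of variables at each marked point.

\subsection{A boundary Harnack estimate}

Let $Q\subset D'$ be a closed region, identified with the square $[-1,1]^2$ by a conformal coordinate $w$ defined in a neighborhood of $Q$.

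\begin{lemma}\label{lem:BHP}
Let $K_\delta$ be simple curves crossing $Q$ from left to right, on which $\Im w\to0$ uniformly. Let $x=x_\delta$ be a vertex in the same component of $\{|w|<\frac14\}\setminus K_\delta$ as $i/8$, from which some path in the graph leaves $Q$ without meeting $K_\delta$. Suppose that $h_\delta$ is harmonic at the vertices above $K_\delta$, has nonnegative boundary values on $K_\delta$, and converges uniformly to $\Im w$ above $K_\delta$. Then $h_\delta(x)>0$ for small $\delta$.
\end{lemma}
\begin{proof}
Kill the walk when it meets $K_\delta$ or leaves $Q$. Let $p>0$ be the probability that the walk from $x$ leaves $Q$, and $p'$ the probability that it leaves through the top. Then $h_\delta(x)\ge p'-o(1)\,p$, so it suffices to show that $p\le Cp'$. Let $k$ be the Green's function of the killed walk with pole at $x$, let $G_Q$ be the Green's function of all of $Q$, and let $q$ be a vertex converging to $i/2$. We show that $p\le Ck(q)\le C'p'$.

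Let $\Gamma$ be the arc of $\{|w|=\frac34\}\setminus K_\delta$ through $3i/4$. It separates $x$ from $\partial Q$ in the region above $K_\delta$. Let $Y$ be the set of endpoints of the edges that meet $\Gamma$ but not $K_\delta$, and take $y\in Y$ with $k(y)>0$. By the maximum principle there is a path from $y$ to $x$, avoiding $K_\delta$, on which $k\ge k(y)$. Consider the trajectories from $q$ that follow the circle $|w|=\frac12$, within distance $\frac1{10}$, clockwise until they meet $K_\delta$, and those that follow it counterclockwise. Each family has probability at least $c$. Any two trajectories, one from each family, together separate $x$ from $y$ in the region above $K_\delta$. So all the trajectories of one family hit the path, and $k(q)\ge c\,k(y)$.

By Lemma~\ref{lem:standard}, $G_Q(q,\cdot)\ge c$ on $Y$. Hence $k\le Ck(q)G_Q(q,\cdot)$ on $Y$, and therefore everywhere beyond $\Gamma$, since $G_Q(q,\cdot)$ is nonnegative and superharmonic. The flux of $k$ through $\partial Q$ is $p$, and that of $G_Q(q,\cdot)$ is $1$. So $p\le Ck(q)$.

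On the circle $|w-i/2|=\frac18$ we have $G_Q(\cdot,q)\le C$. So the killed walk from $x$ reaches this circle with probability at least $c\,k(q)$. From there it leaves through the top with probability at least $c$. Thus $k(q)\le Cp'$.
\end{proof}

\subsection{The endpoints}

Let $\partial_a$ denote the inward normal derivative at $a$.

\begin{lemma}\label{lem:end}
There are numbers $\kappa_a>0$, depending only on $\Net_\delta$ in a small neighborhood of $a$, with the following property. If $f_\delta$ is harmonic in a neighborhood of $a$ in $\bar D$ and converges uniformly to $f$, then $f_\delta(a^\circ)/\kappa_a\to\partial_af$. The same holds at $b$.
\end{lemma}
\begin{proof}
If $\partial_af>0$, then by reflection $f$ is a positive multiple of $\Im w$ for a conformal coordinate $w$ centered at $a$. Lemma~\ref{lem:BHP}, with $K_\delta=Q\cap\partial D$, gives $f_\delta(a^\circ)>0$. Now fix one sequence $h_\delta\to h$ with $\partial_ah=1$, and put $\kappa_a=h_\delta(a^\circ)$. For general $f_\delta$, apply this positivity to $\varepsilon h_\delta\pm(f_\delta-(\partial_af)h_\delta)$ and let $\varepsilon\to0$.
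\end{proof}

\subsection{The double cover at a puncture}

A \emph{spinor} near $z_j$ is an antisymmetric function on the double cover branched at $z_j$. The absolute value of a harmonic spinor satisfies the maximum principle. A bounded harmonic spinor in the continuum has an expansion
\[f(z)=\ell_j(f)\Re\sqrt{z-z_j}+\ell_j'(f)\Im\sqrt{z-z_j}+O(|z-z_j|^{3/2}).\]
It follows that if discrete harmonic spinors converge uniformly on a circle around $z_j$, then they converge uniformly inside it. We evaluate spinors at adjacent lifts of $x_j$ and $y_j$.

\begin{lemma}\label{lem:puncture}
There are invertible $2\times2$ matrices $\Omega_j$, depending only on $\Net_\delta$ in a small neighborhood of $z_j$, with the following property. If $f_\delta$ are harmonic spinors converging uniformly to $f$ near $z_j$, then
\[\Omega_j^{-1}\binom{f_\delta(x_j)}{f_\delta(y_j)}\longrightarrow\binom{\ell_j(f)}{\ell'_j(f)}.\]
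\end{lemma}
\begin{proof}
We drop the index $j$. The main point is the following claim, whose proof follows the nodal argument behind Tutte's embedding theorem:
\begin{quote}
If harmonic spinors $h_\delta$ converge uniformly to $h$, and $h_\delta(x)=h_\delta(y)=0$ along a subsequence, then $\ell(h)=\ell'(h)=0$.
\end{quote}
Suppose not. After scaling, $h=\Im w$ for an odd conformal coordinate $w$ on the double cover. We work in the disk $|w|<1$, where $|h_\delta-\Im w|<\varepsilon$ with $\varepsilon\to0$.

Since $\Pr(e\in\eta)>0$, there are disjoint paths from $x$ and $y$ to $\partial D$. They lift to four disjoint paths, from the lifts $x,y,x',y'$, which lie in this cyclic order around the branch point. Follow each path until it leaves the disk or reaches a vertex with a neighbor where $h_\delta\ne0$. Up to this point $h_\delta=0$ on the path. In the second case the vertex has neighbors of both signs, so by the maximum principle we can continue out of the disk along a path on which $h_\delta$ has a strict sign of our choice. Choose $+$ for $x,x'$ and $-$ for $y,y'$. We get two arms on which $h_\delta\ge0$, and two arms, disjoint from these, on which $h_\delta\le0$.

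Join the two nonnegative arms through the branch point. The resulting curve $\Pi$ separates the two nonpositive arms from each other. It misses the connected set $\{\Im w\le-\varepsilon\}$, so it separates one of these arms, say $\pi$, from that set. Then $\pi$ lies in $\{|\Im w|<\varepsilon\}$, and we may suppose that it ends near $w=1$. Let $Q$ be the square of side $\frac14$ centered at $w=\frac12$; it projects injectively to the plane. The arm $\pi$ crosses $Q$ from left to right, and $\Pi$ separates this crossing from the bottom of $Q$. So $\Pi$ contains a left-right crossing $K_\delta$ of $Q$ below it. Going down the vertical midline of $Q$ we meet an edge of $\pi$ before we meet $K_\delta$. At an endpoint of this edge, Lemma~\ref{lem:BHP} gives $h_\delta>0$. This contradiction proves the claim.

Now let $f^1_\delta,f^2_\delta$ be the harmonic spinors in a small disk with boundary values $\Re\sqrt{z-z_j}$ and $\Im\sqrt{z-z_j}$. They converge to these two functions. Let the columns of $\Omega$ be their values at $x,y$. If $\Omega$ were singular along a subsequence, a convergent sequence of unit null vectors would contradict the claim. So $\Omega$ is invertible. Given $f_\delta$, let $(t_1,t_2)$ be $\Omega^{-1}$ applied to its values at $x,y$. Then
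\[\frac{f_\delta-t_1f^1_\delta-t_2f^2_\delta}{1+|t_1|+|t_2|}\]
vanishes at $x$ and $y$, so $\ell$ and $\ell'$ vanish on each of its subsequential limits. This forces $(t_1,t_2)$ to stay bounded and to converge to $(\ell(f),\ell'(f))$.
\end{proof}

\subsection{Unipotent monodromy}

Our connections are not unitary, so harmonic sections have no maximum principle. The next lemma replaces it near a puncture. To measure sections, we fix a gauge in which the connection is trivial except across disjoint cuts from the punctures to $\partial D$.

\begin{lemma}\label{lem:wind}
Fix a decorated connection and a small disk $B$ of radius $r$ around $z_j$. If $f_\delta$ are sections with $\Delta^\phi f_\delta=0$ in $B$ and boundary values of norm at most $1$, then for $0<s<r$
\[\limsup_{\delta\to0}\ \max_{s\le|x-z_j|\le r}|f_\delta(x)|\le C\log^2(2r/s).\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pf},
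\[|f_\delta(x)|\le\sum_\gamma c(\gamma)\frac{Z(B\setminus\gamma)}{Z(B)}\,\|\phi_\gamma\|,\]
summed over simple paths from $x$ out of $B$. A cycle in $B$ has trace $-2$ if it encloses $z_j$ and $2$ otherwise, so $Z=\det\Delta^j$ on subsets of $B$. By Cramer's rule the ratio is then a product of diagonal entries of Green's functions for $\Delta^j$, and each is at most the corresponding entry for $\Delta$. So $|f_\delta(x)|\le\mathbb E\|\phi_\gamma\|$, where $\gamma$ is the loop erasure of the walk from $x$. The norm $\|\phi_\gamma\|$ grows only linearly in the winding of $\gamma$ about $z_j$, and it remains to bound this winding.

Take $z_j=0$ and use the metric $|dz|/\max(|z|,s)$. For a path, let $V$ be the largest number of non-overlapping time intervals whose two endpoints are at distance at least $\frac15$. Loop erasure can only decrease $V$. At most $V$ excursions of $\gamma$ into $\{|z|<s/2\}$ reach $\{|z|<s/4\}$, and since they are simple, each changes the argument by at most $2\pi$. Between these excursions, each change of argument by $\pi$ is a displacement of at least $\frac12$. So the winding is at most $C(1+V)$.

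In this metric Brownian motion leaves $B$ in expected time $O(\log^2(2r/s))$, and it needs time of order $1$ to move distance $\frac1{10}$. By the invariance principle, the walk from any vertex has $V\le C\log^2(2r/s)$ with probability at least $\frac12$. The Markov property gives the same bound for $\mathbb EV$.
\end{proof}

\section{The scaling limit}\label{sec:limit}

\subsection{Green's function in the continuum}

Rotate the disk so that the punctures have distinct real parts, and take the cuts to be vertical. Between each two consecutive punctures draw two vertical chords, not ending at $a$ or $b$. Let $L_1$ be the union of the left chords and $L_2$ the union of the right ones. A \emph{slab} is a component of $D\setminus L_1$, $D\setminus L_2$ or $D\setminus(L_1\cup L_2)$. Each slab contains at most one puncture.

Fix a decorated connection, and map a punctured slab conformally to the unit disk, with the puncture at $0$. A section becomes a multivalued function with $f(e^{2\pi i}z)=-(1+N)f(z)$. Put $S=\frac12+\frac{N}{2\pi i}$, so that $z^S=z^{1/2}(1+\frac N{2\pi i}\log z)$ has this monodromy. Harmonic sections have expansions $\Re\sum_{k\in\Z}z^{k+S}v_k$ with $v_k\in\CC^2$. So one that grows at most like a power of $\log(1/|z|)$ is bounded. A bounded harmonic section on the slab that vanishes on the boundary is zero: apply the maximum principle first to the spinor $\br uf$, where $u$ is the decoration, and then to the coefficient of $u$. The Green's function of the slab is
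\begin{equation}\label{eq:slab}
\frac1{2\pi}\Re\int_{z\bar w}^{z/w}\frac{t^S}{1-t}\,\frac{dt}t,
\end{equation}
integrated along a ray. Indeed, this has the right singularity at $z=w$. It has no jump when the ray passes through $t=1$, because the residue there is real. It vanishes for $|z|=1$ by the symmetry $t\mapsto1/\bar t$, because $\bar S=1-S$.

Let $g_i$ be the Green's function of the connection on $D\setminus L_i$, and let $P_i$ be the operator of harmonic extension from $L_i$, whose kernel is the normal derivative of \eqref{eq:slab}. Extending from $L_1$ to $L_2$ and back gives an integral operator $P=P_2P_1$ on $L_1$ with a bounded kernel. Suppose its Fredholm determinant $\det(1-P)$ is not zero. A bounded harmonic section on $\bar D$ is fixed by $P$, so it vanishes. The Green's function of the connection on $D$ then exists and equals
\begin{equation}\label{eq:gphi}
g^\phi=g_1+P_1(1-P)^{-1}(g_2+P_2g_1).
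\end{equation}

We write $d_J$ for the determinant $\det(1-P)$ of the scalar connection of $\Delta^J$. In the scalar case $P$ is a strict contraction in the supremum norm, so $d_J>0$.

\subsection{Convergence of sections}

\begin{lemma}\label{lem:stable}
Let $U$ be a slab, or let $U=D$ and $\det(1-P)\ne0$. Let $Y\subset\bar U$ be a point or a chord, and let $W$ be a simply connected neighborhood of $Y$ in $\bar U$, away from the punctures. Let $f_\delta$ and $h_\delta$ be sections on $U$ and $W$. Suppose that $f_\delta$ is harmonic outside an $o(1)$-neighborhood of $Y$, that $f_\delta-h_\delta$ is harmonic on $W$, and that $h_\delta\to h$ locally uniformly on $W\setminus Y$.

Then $f_\delta$ converges locally uniformly away from $Y$ and the punctures. The limit is the unique harmonic section $f$ on $\bar U\setminus Y$, bounded near the punctures, such that $f-h$ extends harmonically to $W$.
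\end{lemma}
\begin{proof}
Remove from $\bar U$ small disks around the punctures and a smaller neighborhood $W'$ of $Y$. Let $m_\delta$ be the maximum of $|f_\delta|$ on what remains. On $W'$ the connection is trivial, so $|f_\delta-h_\delta|\le C(1+m_\delta)$ there. In the small disks we have Lemma~\ref{lem:wind}. By Lemma~\ref{lem:standard}, $f_\delta/(1+m_\delta)$ and $(f_\delta-h_\delta)/(1+m_\delta)$ have harmonic subsequential limits. These grow at most logarithmically at the punctures, and so are bounded there. If $m_\delta\to\infty$ along a subsequence, we get a nonzero bounded harmonic section on $\bar U$, and there is none. So $m_\delta$ is bounded, and every subsequential limit of $f_\delta$ has the stated properties. Two sections with these properties differ by a bounded harmonic section, so they are equal.
\end{proof}

Taking $h_\delta=G(\cdot,y_\delta)v$ for convergent sequences $y_\delta$ and vectors $v$, we find that if $\det(1-P)\ne0$ then
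\begin{equation}\label{eq:Gconv}
G^\phi\to g^\phi\quad\text{uniformly on $\bar D\times\bar D$, away from the diagonal and the punctures.}
\end{equation}
The same holds for each $G^j$.

\subsection{Determinants}

In the network, let $L_i$ stand for the vertices of $A$ incident to an edge that meets the chords $L_i$, and let $P_{i,\delta}$ and $P_\delta=P_{2,\delta}P_{1,\delta}$ be the discrete extension operators. Put $A_i=A\setminus L_i$ and $A_0=A_1\cap A_2$. Eliminating $A_0$ from $\Delta^\phi_A$ leaves a $2\times2$ block matrix $(H_{ik})$ on $L_1\cup L_2$, in which $P_\delta=H_{11}^{-1}H_{12}H_{22}^{-1}H_{21}$. Therefore
\begin{equation}\label{eq:schur}
\det\Delta^\phi_A=\det(1-P_\delta)\,\frac{\det\Delta^\phi_{A_1}\det\Delta^\phi_{A_2}}{\det\Delta^\phi_{A_0}},
\end{equation}
and likewise for each $\Delta^J$.

\begin{lemma}\label{lem:det}
For every decorated connection and for each $\Delta^J$, we have $\det(1-P_\delta)\to\det(1-P)$.
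\end{lemma}
\begin{proof}
Run the walk in $D'$ from a fixed point off the chords, and let $\mu(v)$ be the probability that it first hits $L_1$ at $v$. By Harnack's inequality in $D'$, the walk in $D$ from a vertex away from $L_1$ first hits $L_1$ at $v$ with probability at most $C\mu(v)$. Apply Lemma~\ref{lem:stable} along subsequences, with $Y$ a chord and $h_\delta$ equal to this hitting probability divided by $\mu(v)$, times a fixed vector. It gives $|P_{1,\delta}(x,v)|\le C\mu(v)$ for $x\in L_2$. Applied with $h_\delta$ an ordinary harmonic extension, the same lemma shows that $P_{1,\delta}f_\delta\to P_1f$ uniformly on $L_2$, whenever $f_\delta$ converges uniformly to a continuous $f$. The corresponding statements hold for $P_{2,\delta}$.

Hence $|P_\delta^k(x,v)|\le C^k\mu(v)$ for $x$ near $L_1$. Since this kernel is harmonic in $x$, the functions $P^k_\delta(\cdot,v)/\mu(v)$ are equicontinuous in the limit, uniformly in $v$. Take a fine continuous partition of unity $(\chi_i)$ on the chords, and a vertex $x_i$ in the support of each $\chi_i$. As $\sum_v\mu(v)\le1$, the trace of $P^k_\delta$ is uniformly close to $\sum_i\tr\,(P^k_\delta\chi_i)(x_i)$, and this sum converges to its continuum analogue. So $\tr P_\delta^k\to\tr P^k$. The $k$th term of the Fredholm series is a polynomial in these traces, and by Hadamard's inequality it is at most $C^kk^{k/2}/k!$. The lemma follows by dominated convergence.
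\end{proof}

On a slab containing $z_j$ we have $Z=\det\Delta^j$, and on a slab without a puncture $Z=\det\Delta$. This has two consequences for a positive connection. First, for $J=\{1,\dots,n\}$, Lemma~\ref{lem:positive} gives $Z(A)\ge\det\Delta_A^J$, term by term in \eqref{eq:CRSF}. The slab factors in \eqref{eq:schur} agree for the two connections, so
\[\det(1-P)\ge d_J^2>0.\]
Thus \eqref{eq:Gconv} holds for every positive connection. Second, the slab factors cancel from the following ratio, so that
\begin{equation}\label{eq:calD}
\frac{Z(A)\,(\det\Delta_A)^{n-1}}{\prod_j\det\Delta^j_A}\ \longrightarrow\ \mathcal D(\lambda):=\frac{\det(1-P)^{1/2}\,d_\varnothing^{\,n-1}}{\prod_jd_{\{j\}}}.
\end{equation}

\subsection{Limit}

For $x,y$ near marked points, consider the scalar function $\br{u(x)}{g^\phi(x,y)u(y)}$, where $u$ is the decoration extended by parallel transport. Apply to it, in each variable, the $2n+2$ functionals
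\[\partial_a,\ \ell_1,\ \ell_1',\ \dots,\ \ell_n,\ \ell_n',\ \partial_b.\]
Let $\mathcal M(\lambda)$ be the antisymmetric matrix with these off-diagonal entries. When $x$ and $y$ are near the same puncture the function has no singularity at $x=y$, because $\br uu=0$. So it is a harmonic spinor in each variable, and the entry is defined.

The same is true of the discrete function $\br{u(x)}{G^\phi(x,y)u(y)}$. By \eqref{eq:Gconv} and the maximum principle for spinors, it converges uniformly on each of the relevant products of neighborhoods. We apply Lemmas~\ref{lem:end} and~\ref{lem:puncture} in the first variable. Since they hold along every convergent sequence of second variables, the result converges uniformly in the second variable, and we can apply them again. Thus $M$ converges to $\mathcal M$ after its rows and columns are transformed by $\kappa_a^{-1},\Omega_1^{-1},\dots,\Omega_n^{-1},\kappa_b^{-1}$, and
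\begin{equation}\label{eq:Pflimit}
|\Pf M|=\kappa_a\kappa_b\prod_j|\det\Omega_j|\,\big(|\Pf\mathcal M|+o(1)\big).
\end{equation}
In the same way
\begin{equation}\label{eq:Gab}
\frac{G(a^\circ,b^\circ)}{\kappa_a\kappa_b}\to\partial_a\partial_bg=\frac1{\pi|a-b|^2}.
\end{equation}

Next consider \eqref{eq:onepoint}. Suppose $z_j=0$, $a=e^{i\alpha}$ and $b=e^{i\beta}$. By \eqref{eq:slab} with $N=0$, the normal derivative at $a$ of the limit of $G^j$ has leading term $\frac1\pi\Re\sqrt{ze^{-i\alpha}}$. So the $2\times2$ determinant in \eqref{eq:onepoint} contributes $\pi^{-2}|\sin\frac{\beta-\alpha}2|=s_j/\pi^2$, while $|a-b|=2s_j$. For general $z_j$, a M\"obius map multiplies the ratio by $1/r_j$. Hence
\begin{equation}\label{eq:onelimit}
\Pr(e_j\in\eta)=(1+o(1))\,c(e_j)\,|\det\Omega_j|\,\frac{\det\Delta^j_A}{\det\Delta_A}\cdot\frac{4s_j^3}{\pi r_j}.
\end{equation}

Substitute \eqref{eq:calD}--\eqref{eq:onelimit} into \eqref{eq:PhiG}. Everything that depends on the network cancels, and for each positive connection
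\begin{equation}\label{eq:Phi}
\frac{\Phi_{\Net_\delta}(\lambda)}{\prod_j\Pr(e_j\in\eta)}\ \longrightarrow\ \Phi(\lambda):=\pi|a-b|^2\,\mathcal D(\lambda)\,|\Pf\mathcal M(\lambda)|\,\prod_{j=1}^n\frac{\pi r_j}{4s_j^3}.
\end{equation}

\begin{theorem}\label{thm:limit}
In any triangulation, $\Phi$ extends holomorphically to $(\CC\setminus\{0\})^{3n+1}$. For a tour $T$, let $R_T$ be the coefficient of $w_T$ in the Laurent series of $\Phi$, in a triangulation containing $T$. Then
\[\frac{\Pr(e_1,\dots,e_n\in\eta\text{ and $\eta$ has type $T$})}{\prod_j\Pr(e_j\in\eta)}\to R_T
\quad\text{and}\quad
\frac{\Pr(e_1,\dots,e_n\in\eta)}{\prod_j\Pr(e_j\in\eta)}\to R:=\sum_TR_T<\infty.\]
The limits depend only on $a,b,z_1,\dots,z_n$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:exact}, the left side of \eqref{eq:Phi} is a Laurent polynomial with nonnegative coefficients. On the set where $1/t\le|\lambda_\alpha|\le t$ for all $\alpha$, it is bounded by the sum of its values at the points with all $\lambda_\alpha=t^{\pm1}$. These values converge. By Vitali's theorem the polynomials converge locally uniformly on $(\CC\setminus\{0\})^{3n+1}$, and so each coefficient converges. This gives the first limit.

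For the second, fix one triangulation. By Theorem~\ref{thm:exact}, the tours with $w_T(\one)>L$ have total probability at most $\Phi_{\Net_\delta}(\one)/L$. Their contribution to the ratio is therefore at most $(\Phi(\one)+o(1))/L$. By \eqref{eq:finite} there are finitely many other tours. Let $\delta\to0$ and then $L\to\infty$.
\end{proof}

A vertex $v$ lies on $\eta$ exactly when two of its edges do, so $1_{v\in\eta}=\frac12\sum_{e\ni v}1_{e\in\eta}$. Since the theorem holds along every sequence of edges, it also holds for vertices.

\section{The square lattice and \texorpdfstring{$\SLE$}{SLE(2)}}\label{sec:SLE}

Since $R$ does not depend on the networks, we can identify it using $\delta\Z^2$. We take the lattice approximation of the disk used in \cite{LV}; moving the drawing by $o(1)$ puts it in our form. Theorem~\ref{thm:limit} holds along every convergent sequence of vertices, so the convergence is locally uniform and $R$ is continuous.

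We use the following results. There is a constant $c_*$ such that
\begin{equation}\label{eq:BLV}
\Pr(v\in\eta)=(1+o(1))\,c_*\delta^{3/4}\,\GS(v)
\end{equation}
locally uniformly in $D$ \cite{BLV}, in the form stated in \cite[\S2.1]{LV}. When each edge is traversed in time $c_*^{-1}\delta^{5/4}$, the path $\eta$ converges in law to $\SLE$ parametrized by its Minkowski content $\nu$ \cite{LV}. So the measure $\nu_\delta$ with mass $c_*^{-1}\delta^{5/4}$ at each vertex of $\eta$ converges in law to $\nu$. For a closed square $U\subset D$, almost surely
\[\nu(U)=\lim_{\varepsilon\to0}\varepsilon^{-3/4}\operatorname{Area}\{z\in U:\dist(z,\gamma)\le\varepsilon\}\]
and $\nu(\partial U)=0$ \cite{LR}. Each moment of the quantity inside the limit is bounded in $\varepsilon$, and the limit defining $\GS$ is dominated on compact sets of distinct points, by the multi-point estimate of \cite{RZ17}. So for disjoint closed squares
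\begin{equation}\label{eq:moments}
\mathbb E\,\nu(U_1)\cdots\nu(U_n)=\int_{U_1\times\dots\times U_n}\GS.
\end{equation}

To pass from convergence in law to convergence of moments we need one more estimate.

\begin{lemma}\label{lem:UI}
For every compact $U\subset D$ and every $p$, the moment $\mathbb E\,\nu_\delta(U)^p$ is bounded as $\delta\to0$.
\end{lemma}
\begin{proof}
We first remove the conditioning. Let $B$ be a disk with closure in $D$ that contains the $2r$-neighborhood of $U$, for some $r>0$. Let $\xi$ be the restriction of the wired spanning tree to $B$. Let $H(x)$ be the probability that the walk from $x$ exits at $b$, and let $H^\xi(x)$ be the same probability after the edges of $B$ are contracted or deleted according to $\xi$. Conditioning the branch from $a^\circ$ to end at $b$ multiplies the law of $\xi$ by $H^\xi(a^\circ)/H(a^\circ)$. With $m=\max_BH^\xi$, we have for $x\notin B$
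\[H^\xi(x)\le H(x)+m\Pr\nolimits_x(\text{hit }B).\]
Apply this on a circle between $B$ and $\partial D$, where the last probability is at most $1-c$. With Harnack's inequality it gives $m\le C\min_BH$. Then apply it at $a^\circ$, where $H(a^\circ)\ge\Pr_{a^\circ}(\text{hit }B)\min_BH$. It gives $H^\xi(a^\circ)\le CH(a^\circ)$.

From each vertex of $\eta\cap U$, two disjoint paths of $\xi$ travel distance $r$. It is thus enough to bound the moments of the number $Y$ of such vertices in the unconditioned tree. Each of them lies on the branch from some vertex at distance at least $r$.

We follow Schramm's argument \cite{Sch}. Take increasing sets $N_k$ of $O(4^k)$ vertices, with $N_k$ being $2^{-k}$-dense and the last one containing all vertices. Let $S_k$ be the union of $\partial D$ and the branches from $N_k$. A walk hits $S_k$ with probability at least $c$ each time it moves distance $C2^{-k}$. By Wilson's algorithm, the probability that some branch from $N_{k+1}$ travels distance $2^{-k/2}$ before joining $S_k$ is at most $C4^k\exp(-c2^{k/2})$. Let $k^*$ be the least $k$ such that this happens for no index $j\ge k$ and $2\sum_{j\ge k}2^{-j/2}<r$. Then every branch joins $S_{k^*}$ within distance less than $r$ from its start, so $Y\le|S_{k^*}|$.

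The length of each branch has $L^{2p}$ norm $O(\delta^{-5/4})$. This follows from the exponential moment bound of Barlow and Masson \cite[Thm.~1.1]{BM}, together with the fact that LERW to distance $N$ has expected length $O(N^{5/4})$ \cite{Law14}. Hence
\[\|Y\|_p\le C\delta^{-5/4}\sum_k4^k\Pr(k^*=k)^{1/2p}=O(\delta^{-5/4}).\qedhere\]
\end{proof}

By Lemma~\ref{lem:UI}, $\mathbb E\,\nu_\delta(U_1)\cdots\nu_\delta(U_n)$ converges to \eqref{eq:moments}. By Theorem~\ref{thm:limit} and \eqref{eq:BLV}, it also converges to the integral of $R\prod_j\GS(z_j)$ over $U_1\times\dots\times U_n$. Both integrands are continuous, so they are equal. We have proved the following.

\begin{theorem}\label{thm:main}
Let $D$ be a Jordan domain with analytic boundary, and let $\Net_\delta$ be planar networks satisfying the invariance principle of Section~\ref{sec:IP}. Let $\eta$ be the LERW in $D$ between boundary edges converging to distinct points $a,b$. Let $e_1,\dots,e_n$ be edges, or vertices, that converge to distinct points $z_1,\dots,z_n\in D$ and satisfy $\Pr(e_j\in\eta)>0$. Then \eqref{eq:main} holds. In particular, for vertices of $\delta\Z^2$,
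\[\Pr(v_1,\dots,v_n\in\eta)=(1+o(1))\,(c_*\delta^{3/4})^n\,\GS(z_1,\dots,z_n).\]
In the unit disk the Green's function of $\SLE$ is
\begin{equation}\label{eq:SLEformula}
\GS(z_1,\dots,z_n)=\pi|a-b|^2\Big(\frac{\pi\hat c}4\Big)^n\prod_{j=1}^n(1-|z_j|^2)^{1/4}\ \sum_{\text{\rm tours }T}\,[w_T]\Big(\mathcal D(\lambda)\,|\Pf\mathcal M(\lambda)|\Big),
\end{equation}
where $[w_T]$ is the coefficient of $w_T$ in the Laurent expansion for positive $\lambda$, in any triangulation containing $T$.
\end{theorem}

The functions $\mathcal D$ and $\mathcal M$ are given by \eqref{eq:slab}, \eqref{eq:gphi} and \eqref{eq:calD}.

\section{Local statistics and change of domain}\label{sec:further}

\subsection{Independence of the local pictures}

We return to the general networks of Theorem~\ref{thm:main}, and view $\eta$ as a branch of the conditioned spanning tree.

\begin{theorem}
Let $E_j$ be an event that depends on the edges of the tree within distance $o(1)$ of $z_j$, and suppose $\Pr(E_j\mid e_j\in\eta)>0$. Then
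\[\Pr(E_1\cap\dots\cap E_n\mid e_1,\dots,e_n\in\eta)=(1+o(1))\prod_j\Pr(E_j\mid e_j\in\eta).\]
\end{theorem}
\begin{proof}
As $R>0$, it suffices to show that
\begin{equation}\label{eq:localratio}
\frac{\Pr(E_j\text{ and }e_j\in\eta\text{ for all }j)}{\prod_j\Pr(E_j\text{ and }e_j\in\eta)}\to R.
\end{equation}
By summing, we may assume that each $E_j$ requires certain edges to be present and certain others absent. To \emph{modify} the network at $z_j$, multiply the conductances of the former by $t$ and of the latter by $1/t$. Let a prime refer to the network modified at all the points, and a superscript $(j)$ to the network modified only at $z_j$. Let $W=G(a^\circ,b^\circ)\det\Delta_A$, which is proportional to the total weight of the conditioned trees. As $t\to\infty$ for fixed $\delta$, the quantity
\begin{equation}\label{eq:three}
\frac{\Pr'(e_1,\dots,e_n\in\eta)}{\prod_j\Pr'(e_j\in\eta)}\cdot\prod_j\frac{\Pr'(e_j\in\eta)}{\Pr^{(j)}(e_j\in\eta)}\cdot\frac{W'\,W^{n-1}}{\prod_jW^{(j)}}
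\end{equation}
tends to the left side of \eqref{eq:localratio}. Choose $t=t_\delta$ so that the difference tends to $0$.

The modified networks still satisfy the invariance principle, because a walk that has left a small disk around $z_j$ is unlikely to return to within $o(1)$ of $z_j$. They have the same normalization in Lemma~\ref{lem:standard}, since it can be read off in a disk away from the $z_j$. So the first factor in \eqref{eq:three} tends to $R$. By \eqref{eq:schur} and Lemma~\ref{lem:det}, the determinants $\det\Delta_A$ and $\det\Delta^j_A$ are, up to factors with universal positive limits, products and quotients of determinants of slabs. Each slab sees at most one modification. With \eqref{eq:Gab} this shows that the third factor tends to $1$. In $\det\Delta^j_A/\det\Delta_A$ only the slabs containing $z_j$ remain, so by \eqref{eq:onelimit} the second factor also tends to $1$.
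\end{proof}

\subsection{Changing the domain}

Finally we show that the one-edge probabilities in \eqref{eq:main} depend on the domain in a universal way. So the exponent $3/4$ also requires only the invariance principle.

\begin{theorem}
Let $(D,a,b)$ and $(\tilde D,\tilde a,\tilde b)$ both satisfy the hypotheses of Theorem~\ref{thm:main}, for the same networks and the same edge $e\to z$. Then
\[\frac{\Pr(e\in\eta)}{\Pr(e\in\tilde\eta)}\to\frac{\GS_{D,a,b}(z)}{\GS_{\tilde D,\tilde a,\tilde b}(z)}.\]
\end{theorem}
\begin{proof}
For a domain $U$ let $\Lambda(U)=\det\Delta^1_U/\det\Delta_U$, with the puncture at $z$. This equals $1$ if $U$ is simply connected and does not contain $z$. Equation~\eqref{eq:schur} and the proof of Lemma~\ref{lem:det} apply to any two disjoint systems of chords in a Jordan domain bounded by analytic arcs. Let $Q$ be a small square of side $4r$ centered at $z$. Let $L_1$ be the two chords of $D$ that contain the vertical sides of $Q$, and $L_2$ the two vertical chords at distance $r$ from $z$. The components of $D\setminus L_2$ and $D\setminus(L_1\cup L_2)$ containing $z$ coincide. So if $U$ is the component of $D\setminus L_1$ containing $z$, then $\Lambda(D)/\Lambda(U)$ has a positive limit that does not depend on the networks. The same argument with horizontal chords of $U$ applies to $\Lambda(U)/\Lambda(Q)$.

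By \eqref{eq:onelimit}, the ratio of $\Pr(e\in\eta)$ to the local quantity $c(e)\,|\det\Omega|\,\Lambda(Q)$ therefore has a positive limit that does not depend on the networks. The same holds for $\tilde\eta$, with the same $Q$. We evaluate the quotient of the two limits on $\delta\Z^2$, where \eqref{eq:BLV} holds for both domains.
\end{proof}

\end{document}
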